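\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ploc}{\mathcal P_{\mathrm{loc}}}
\newcommand{\se}{\mathsf e}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Collisions in nonlinear Schr\"odinger systems]{Collisions of solitary waves in nonlinear Schr\"odinger systems: capture, critical speed and resonance windows}
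\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe, for all time, slow collisions of two solitary waves carried by different components of a one-dimensional Schr\"odinger system, when the coupling is attractive and one wave is light and narrow. For the cubic system there is a critical speed, which we compute explicitly to leading order. Above it the waves cross and separate. Below it they capture each other and stay bound forever. When the nonlinearity of the heavy wave is a power close to $5$, we prove that the speeds below the critical one contain $n$-bounce resonance windows, up to any prescribed order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about collisions of solitary waves in the system
\begin{equation}\label{nls}\tag{NLS}
\left\{\begin{aligned}
i\partial_tu_1+\partial_{xx}u_1+|u_1|^{q-1}u_1+\beta|u_2|^2u_1&=0,\\
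i\partial_tu_2+\partial_{xx}u_2+\mu|u_2|^2u_2+\beta|u_1|^2u_2&=0,
\end{aligned}\right.
\end{equation}
where $u_j:\R\times\R\to\mathbb C$, $\mu,\beta>0$ and $3\le q<5$. The main case is $q=3$. It is the cubic system used for coupled optical modes and for two-species condensates, and it is integrable when $\mu=\beta=1$. Larger values of $q$ will serve to give the first wave an internal mode. The system is globally well posed in $H^1\times H^1$ and conserves the energy, the total momentum and the mass of each component \cite{Ca}.

Solutions of the cubic system in which each component converges to a scalar solitary wave at one end of the time axis were constructed by Ianni and Le Coz \cite{IL} for large relative speeds, and by Delebecque, Le Coz and Weish\"aupl \cite{DLW} for any nonzero relative speed. The latter authors asked what becomes of the two waves when they meet, and explored the question numerically.

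Simulations of non-integrable models give a recurring picture. Above a critical speed the waves interact once and separate. Below it they may be captured. For speeds in certain windows they instead meet $n\ge2$ times and then escape. These windows were studied for kinks by Campbell, Schonfeld and Wingate \cite{CSW}, and found in the cubic Schr\"odinger system by Yang and Tan \cite{YT}. The accepted explanations are formal. Capture is attributed to the energy lost to radiation \cite{KM}. The windows are attributed to an exchange of energy with an internal mode, which Goodman and Haberman \cite{GH05,GH07} analysed in finite-dimensional models. For one such model the critical speed was obtained rigorously in \cite{GGS}.

Rigorous results for the partial differential equations concern other regimes. Martel and Merle \cite{MM} described the inelastic crossing of two quartic KdV solitons. For scalar Schr\"odinger equations, fast collisions \cite{AFS} and the collision of a large and a small soliton \cite{Pe} have been described over long finite times. Moutinho \cite{Mo} treated slow solitons that repel each other. For the cubic system, Martel and Nguyen \cite{MN} constructed waves that separate logarithmically. We know of no published proof of capture, or of resonance windows, in a two-soliton collision for a Schr\"odinger equation or system. Our goal is to prove both.

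\subsection{The main results}

Let $Q$ be the positive even $H^1$ solution of $Q''-Q+Q^q=0$. For $\lambda>0$ set
\[
\Phi(x)=\sqrt{\lambda/2}\,\sech(\lambda x),\qquad \eps=4\lambda/\mu .
\]
Then $e^{it}Q$ and $e^{i\lambda^2t}\sqrt\eps\,\Phi$ are standing waves of the two uncoupled equations. The second has mass $\eps$ and width $1/\lambda$. We send it towards the first with speed $v>0$ from a distance $D$, that is, we start from
\[
\mathbf R_{v,D}=\big(Q(x),\ \sqrt\eps\,e^{ivx/2}\Phi(x+D)\big).
\]
We work in the regime where the second wave is light and narrow. Precisely, for a fixed $\delta\in(0,\frac12)$,
\begin{equation}\label{regime}
\lambda^{-4+\delta}\le\eps\le\lambda^{-3-\delta},\qquad\lambda\text{ large}.
\end{equation}
The centers $x_j(t)$ of a solution and their relative position $y(t)$ are defined by
\[
\int|u_j(t,x)|^2\tanh(x-x_j(t))\,dx=0,\qquad y=x_2-x_1 .
\]
The critical speed is
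\[
v_c=2\sqrt{\eps\Gamma},
\]
where $\Gamma=\Gamma(q,\beta)$ is defined in \eqref{Z}. For $q=3$ it is the positive number
\begin{equation}\label{Gamma}
\Gamma=\frac\beta\pi\int_0^\infty\frac{\cosh\pi k}{1+k^2}\,b(k)^2dk,\qquad
b(k)=\int_0^\infty e^{-a\cosh s}(1-k^2-2a\cosh s)\cos(ks)\,ds,
\end{equation}
with $a=(1+k^2)/\sqrt{8\beta}$.

\begin{theorem}\label{thm1}
Let $q=3$, $\beta>0$ and $\delta\in(0,\frac12)$. There exist $\lambda_0,v_0,C>0$ with the following property. Assume \eqref{regime}, $\lambda\ge\lambda_0$, $0<v\le v_0$ and $D\ge\lambda/v$. Let $(u_1,u_2)$ be a solution of \eqref{nls} whose initial data lie within $e^{-D/100}$ of $\mathbf R_{v,D}$ in $H^1\times H^1$. Then both waves keep their shape: for all $t\ge0$,
\begin{equation}\label{shape}
\inf_\theta\|u_1-e^{i\theta}Q(\cdot-x_1)\|_{H^1}\le C\sqrt\eps,\qquad
\big\|\eps^{-1/2}|u_2|-\Phi(\cdot-x_2)\big\|_{L^2}\le C/\lambda .
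\end{equation}
Moreover:
\begin{itemize}
\item[(i)] \emph{(Capture)} If $v\le(1-\delta)v_c$, then $|y(t)|\le\frac12\log(1/\eps)$ for all large $t$.
\item[(ii)] \emph{(Transmission)} If $v\ge(1+\delta)v_c$, then for all large $t$,
\[
(1-\delta)\sqrt{v^2-v_c^2}\ \le\ y(t)/t\ \le\ (1+\delta)v .
\]
\end{itemize}
\end{theorem}

\begin{remark}
The theorem is uniform as $D\to\infty$ and covers waves that come from infinity. Indeed, reversing time in \cite[Theorem 1]{DLW} gives a solution which, at time $-D/v$ and up to constant phases, is within $O(e^{-D/48})$ of $\mathbf R_{v,D}$. In case (i) this solution consists of two free waves as $t\to-\infty$ and of a bound pair as $t\to+\infty$. The same holds forward in time for an open set of data around it.
\end{remark}

In this regime the cubic system therefore has no escape window below $(1-\delta)v_c$. An internal mode changes the picture.

\begin{theorem}\label{thm2}
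Let $N\ge2$. For every $q<5$ close enough to $5$ there is $\beta>0$ such that $\Gamma>0$ and the following holds. For each $\delta\in(0,\frac12)$ there exist $\lambda_0,c>0$. Assume \eqref{regime}, $\lambda\ge\lambda_0$ and $D\ge3\lambda/v_c$. Let $\mathcal W_n$ be the set of $v\in[v_c/3,2v_c/3]$ for which the solution with data $\mathbf R_{v,D}$ satisfies
\[
y\text{ has exactly $n$ zeros on }[0,\infty),\qquad\liminf_{t\to\infty}|y(t)|/t>0 .
\]
Then, for $2\le n\le N$, the set $\mathcal W_n$ has at least $c\,\eps^{-(n-1)/2}$ connected components with nonempty interior.
\end{theorem}

For $v\in\mathcal W_n$ the light wave is reflected if $n$ is even and transmitted if $n$ is odd. The estimates \eqref{shape} hold here too.

\begin{remark}
The regime \eqref{regime} does not contain the case of equal coefficients simulated in \cite{DLW,YT}. We say nothing about speeds $v=(1+o(1))v_c$, and we do not prove that a captured pair relaxes to a standing wave.
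\end{remark}

\subsection{The scheme of the proof}

The light wave moves like a particle of kinetic energy $\eps v^2/4$ in the potential $-\beta Q^2$. Each time it crosses the heavy wave, it leaves there a perturbation of energy $\eps^2\Gamma$. Comparing the two energies gives $v_c$. This balance is the one used formally in \cite{KM}. The proof rests on two tools:
\begin{itemize}
\item a scattering law that determines any fixed number of successive crossings. It is a rigorous, infinite-dimensional version of the separatrix map of \cite{GH07};
\item an almost monotonicity property of a localized momentum, which shows that emitted radiation is never recovered and that an escaping wave never turns back.
\end{itemize}
The localized momentum comes from Martel, Merle and Tsai \cite{MMT}. For a cubic nonlinearity the usual estimate of its variation diverges logarithmically in time. We remove the divergence by a touching argument of the kind used for viscosity solutions.

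Section \ref{sec2} deduces the theorems from two propositions and two lemmas on the linearized flow. Section \ref{sec3} contains the estimates over the duration of the collision, and Section \ref{sec4} those for all later times. The two lemmas are proved in Appendix \ref{app}.

\section{Capture and resonance windows}\label{sec2}

We write $\|\cdot\|$ for the $L^2$ norm and $\langle f,g\rangle=\Re\int f\bar g$. Constants depend on $q$ and $\beta$; those written $C_N$ may also depend on $N$ and $\delta$. The notation $o(1)$ refers to $\lambda\to\infty$ and $v\to0$, uniformly in everything but $q,\beta,\delta,N$. Our standing assumption is
\begin{equation}\label{standing}
\parbox{0.85\textwidth}{\eqref{regime} holds, $v$ is small, $D\ge\lambda/(2v)$, and the initial data have the same two masses as $\mathbf R_{v,D}$ and lie within $e^{-D/150}$ of it in $H^1\times H^1$.}
\end{equation}

\subsection{The scattering law}

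Let $L_+=-\partial_{xx}+1-qQ^{q-1}$ and $L_-=-\partial_{xx}+1-Q^{q-1}$, and set
\[
\cL z=L_+\Re z+iL_-\Im z,\qquad\cA=-i\cL,\qquad\Lambda Q=\tfrac1{q-1}Q+\tfrac12xQ'.
\]
We use the following facts from \cite{We85}; see also \cite[Section 2.1]{CGNT}. The generalized kernel of $\cA$ is $\cN=\operatorname{span}_\R\{iQ,Q',\Lambda Q,ixQ\}$, and $\cL\cN=\operatorname{span}_\R\{Q,iQ'\}$. The projection $\Pi$ along $\cN$ onto $(i\cN)^\perp$ commutes with $\cA$. On $X=\Pi H^1$, the norm $\|z\|_X=\langle\cL z,z\rangle^{1/2}$ is equivalent to the $H^1$ norm. It follows that $\cA:\Pi H^{s+2}\to\Pi H^s$ is an isomorphism for all $s$, and that $U(t)=e^{t\cA}$ is a group of isometries of $X$.

Let $y_0$ solve $\dot y_0=2\sqrt\beta\,Q(y_0)$, $y_0(0)=0$. This is the zero energy orbit of the particle. Let $F_0(a)=\Pi(i\beta Q\delta_a)$, where $\delta_a$ is the Dirac mass at $a$, and define
\begin{equation}\label{Z}
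Z=\int_\R U(-s)\cA^{-2}\partial_s^2\big[F_0(y_0(s))\big]ds,\qquad\Gamma=\|Z\|_X^2 .
\end{equation}
The integral converges in $X$, because the $H^{-3}$ norm of $\partial_s^2[F_0(y_0)]$ is $O(Q(y_0)^3)=O((1+|s|)^{-3})$. Put $Z_m=Z$ for odd $m$ and $Z_m=Z(-\,\cdot)$ for even $m$. If $t_1<t_2<\dots$ are the zeros of $y$, set
\[
\Sigma_n=\sum_{m=1}^nU(t_n-t_m)Z_m,\qquad a_n=\|\Sigma_n\|_X^2-\frac{v^2}{4\eps}.
\]

\begin{proposition}[Scattering law]\label{law}
Fix $N$ and assume \eqref{standing}. Then \eqref{shape} holds, and $t_1$ exists and is a simple zero. Let $n\le N$, and suppose that $a_m\ge\delta$ for all $m<n$.
\begin{itemize}
\item[(i)] If $a_n\ge\delta$, then $t_{n+1}$ exists and is a simple zero, and
\[
t_{n+1}-t_n=\frac{\pi+o(1)}{2\sqrt{\eps a_n}} .
\]
At $t^*=(t_n+t_{n+1})/2$ we have $|y|\le\frac12\log(1/\eps)+C_N$ and, for some $\theta\in\R$,
\begin{equation}\label{farfield}
\big(e^{-i\theta}u_1,u_2\big)(t^*,\cdot+x_1(t^*))=\big(\eps U(t^*-t_n)\Sigma_n,0\big)+o(\eps)\quad\text{in }H^1(|x|>\eps^{-1/2}).
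\end{equation}
\item[(ii)] If $a_n\le-\delta$, then $y$ has no further zero, and for all large $t$,
\[
(2-o(1))\sqrt{\eps|a_n|}\le(-1)^{n-1}\dot y(t)\le(1+o(1))v .
\]
\end{itemize}
\end{proposition}

The second ingredient is a criterion for capture. Fix a smooth convex function $\Psi_0$ that vanishes on $(-\infty,1]$, is positive on $(1,\infty)$, has slope $1$ on $[2,\infty)$, and satisfies $\Psi_0''=\chi^2$ with $\chi$ smooth. Given $\ell>0$, a time $t^*$ and $s_0\ge1$, put
\[
\Psi=\ell\Psi_0(\cdot/\ell),\qquad s=t-t^*+s_0,\qquad\xi=(x-x_1(t^*))/s .
\]
With $\varrho=|u_1|^2+|u_2|^2$ and $\jmath=2\Im(\bar u_1\partial_xu_1+\bar u_2\partial_xu_2)$, the localized momentum is
\begin{equation}\label{Ploc}
\Ploc(t)=\int\Big(\Psi'(\xi)\,\jmath+\big(\Psi(\xi)-\xi\Psi'(\xi)\big)\varrho\Big)dx .
\end{equation}

\begin{proposition}[Trapping]\label{trap}
There is $C_0=C_0(q,\beta)$ with the following property. Assume \eqref{standing} and $v\le v_c$, and take $\ell=1$ and $s_0\ge\eps^{-1/2}$. If $|y(t^*)|\le\frac34\log(1/\eps)$ and $\Ploc(t^*)\ge C_0\eps^2$, then $|y(t)|\le\frac12\log(1/\eps)-1$ for all $t\ge t^*$.
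\end{proposition}

Finally we need to know what $Z$ is made of. Let $M=1-\partial_{xx}$ and $\hat f(k)=\int e^{-ikx}f\,dx$.

\begin{lemma}[Pure radiation]\label{cubic}
Let $q=3$. There is an $\R$-linear isometry $\cT:X\to H^1$ which commutes with $x\mapsto-x$ and satisfies $\cT U(t)=e^{-itM}\cT$. There is a Fourier multiplier $\cT_+$, with symbol of modulus one, such that $\|z-\cT_+^{-1}\cT z\|_{H^1(x>R)}\lesssim e^{-cR}\|z\|_X$. Moreover
\[
\widehat{\cT Z}(k)=i\sqrt\beta\,\frac{e^{\pi k/2}b(k)}{1+k^2},
\]
and this function is nonzero almost everywhere. In particular \eqref{Gamma} holds.
\end{lemma}

\begin{lemma}[Dominant internal mode]\label{mode}
Let $N\ge2$. For every $q<5$ close enough to $5$ there are $\beta,\nu>0$ and an orthogonal splitting $X=X'\oplus X''$, invariant under $U(t)$ and $x\mapsto-x$, with the following properties. The space $X'\simeq\mathbb C$ consists of even functions, and $U(t)$ acts on it as $e^{-i\nu t}$. The components of $Z$ satisfy $Z'\ne0$ and $\|Z''\|_X\le\|Z'\|_X/(4N)$.
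\end{lemma}

\subsection{Proof of Theorem \ref{thm1}}

We first normalize the masses. Replace $u_j$ by $\alpha u_j(\alpha^2t,\alpha x)$, with $\alpha=1+O(e^{-D/100})$ chosen so that $\|u_1\|=\|Q\|$. Then redefine $\eps=\|u_2\|^2$ and $\lambda=\mu\eps/4$. The new data satisfy \eqref{standing} with a smaller $\delta$. The new centers differ from the rescaled old ones by $O(|\alpha-1|)$. So we may assume \eqref{standing}, and we may use Proposition \ref{law} with $\delta$ as small as we wish.

Since $4\eps a_1=v_c^2-v^2$, part (ii) follows from Proposition \ref{law}(ii) with $n=1$.

For part (i), let $N$ be a large even integer, to be chosen in terms of $\beta$ and $\delta$ only. It suffices to consider sequences along which $\lambda\to\infty$ and $v^2/(4\eps)\to\eta\in[0,(1-\delta)\Gamma]$. By Lemma \ref{cubic} and the Riemann--Lebesgue lemma, $U(t)\to0$ weakly as $t\to\infty$. Proposition \ref{law}(i) then gives, by induction on $n\le N$,
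\[
a_n\to n\Gamma-\eta>0,\qquad\sqrt\eps\,(t_{n+1}-t_1)\to\frac\pi2\sum_{m=1}^n(m\Gamma-\eta)^{-1/2}=\pi\sqrt{n/\Gamma}+O(1),
\]
where $O(1)$ depends only on $\beta$ and $\delta$. Take $t^*=(t_N+t_{N+1})/2$, $s_0=t^*-t_1$ and $\ell=1$. The ratios $(t^*-t_n)/s_0$ have limits $\alpha_n\in(0,1]$. For $N$ large we have $s_0\ge\eps^{-1/2}$, and $\alpha_n\ge\frac14$ for $n\le N/2$.

The weights in \eqref{Ploc} are bounded and supported in $x-x_1(t^*)\ge s_0$. By \eqref{farfield} and Lemma \ref{cubic}, we may therefore compute $\eps^{-2}\Ploc(t^*)$ up to $o(1)$ by replacing the solution, centered at $x_1(t^*)$, with
\[
\Big(\sum_{n=1}^Ne^{-i(t^*-t_n)M}f_n,\ 0\Big),\qquad f_n=\cT_+^{-1}\cT Z_n .
\]
Recall that $e^{itM}xe^{-itM}=x-2it\partial_x$. Hence, if $\omega$ is bounded and continuous, $s_0\to\infty$ and $t/s_0\to\alpha$, then $e^{itM}\omega(x/s_0)e^{-itM}$ converges strongly on $L^2$ to the multiplier with symbol $\omega(2\alpha k)$. The cross terms tend to zero by the Riemann--Lebesgue lemma. We obtain
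\[
\eps^{-2}\Ploc(t^*)\to\sum_{n=1}^N\frac1{2\pi}\int\Big(\Psi(2\alpha_nk)+2k(1-\alpha_n)\Psi'(2\alpha_nk)\Big)|\hat f_n(k)|^2dk .
\]
Every term is nonnegative. Each term with $n\le N/2$ is at least
\[
c_0=\min_\pm\frac1{2\pi}\int\Psi(k/2)|\widehat{\cT Z}(\pm k)|^2dk>0 .
\]
We choose $N>2C_0/c_0$ and apply Proposition \ref{trap}. \qed

\subsection{Proof of Theorem \ref{thm2}}

Take $q$ and $\beta$ as in Lemma \ref{mode}, and let $\gamma=\|Z'\|_X$ and $\eta=v^2/(4\eps\gamma^2)$. Define
\[
\zeta_1=1,\qquad\zeta_{m+1}=1+e^{-i\nu(t_{m+1}-t_m)}\zeta_m .
\]
The component of $\Sigma_m$ in $X'$ is $\zeta_mZ'$. Therefore, for $m\le N$,
\begin{equation}\label{am}
0\le\gamma^{-2}a_m-\big(|\zeta_m|^2-\eta\big)\le\tfrac1{16}.
\end{equation}
Let $I_1$ be the interval of speeds where $\frac14\le\eta\le\frac38$. It lies in $[v_c/3,2v_c/3]$, since $\gamma^2\le\Gamma\le\frac{17}{16}\gamma^2$. On $I_1$, by \eqref{am},
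\[
|\zeta_m|\ge1\ \Rightarrow\ a_m\ge\tfrac58\gamma^2,\qquad|\zeta_m|\le\tfrac13\ \Rightarrow\ a_m\le-\tfrac1{16}\gamma^2 .
\]
We use Proposition \ref{law} with $\delta\le\gamma^2/16$. The zeros it provides are simple, and the solution depends continuously on $v$. So these zeros, and the $\zeta_m$, are continuous in $v$.

We call $I_1$ good of order $1$. For $m\ge2$, a compact interval $I\subset I_1$ is good of order $m$ if $1\le|\zeta_l|\le\frac54$ on $I$ for all $l\le m$, and $|\zeta_m|$ takes the values $1$ and $\frac54$ at the endpoints.

Let $I$ be good of order $m<N$. Then $t_{m+1}$ exists on $I$, and $\frac58\le\gamma^{-2}a_m\le2$. The values of $\gamma^{-2}a_m$ at the two endpoints differ by $\frac18$ if $m=1$, and by at least $\frac9{16}-\frac18-\frac1{16}$ if $m\ge2$. By Proposition \ref{law}(i), the values of $t_{m+1}-t_m$ at the endpoints differ by at least $c\eps^{-1/2}$. Since $|\zeta_m|\ge1$ and $|\zeta_m-1|\le\frac54$, the number $\zeta_m$ avoids $(-\infty,0]$. Hence the phase
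\[
\varphi=\operatorname{Arg}\zeta_m-\nu(t_{m+1}-t_m)
\]
is continuous on $I$ and changes by at least $c\eps^{-1/2}$. So $I$ contains at least $c\eps^{-1/2}$ subintervals, with disjoint interiors, at whose endpoints $\varphi$ takes consecutive values in $2\pi\mathbb Z$.

Consider one of them, and note that $\zeta_{m+1}=1+e^{i\varphi}|\zeta_m|$. At the endpoints $|\zeta_{m+1}|\ge2$, so $y$ has at least $m+2$ zeros and the endpoints are not in $\mathcal W_{m+1}$. At some interior point $e^{i\varphi}=-1$ and $|\zeta_{m+1}|\le\frac14$. By Proposition \ref{law}(ii), a neighborhood of that point lies in $\mathcal W_{m+1}$. By the intermediate value theorem, the subinterval also contains a good interval of order $m+1$. The theorem follows by induction on $m$. \qed

\section{Uniform estimates}\label{sec3}

We assume \eqref{standing} and write $u=u_1$ and $\phi=\eps^{-1/2}u_2$, so that $\|\phi\|=1$ and
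\[
i\partial_t\phi+\partial_{xx}\phi+4\lambda|\phi|^2\phi+\beta|u|^2\phi=0 .
\]
We often use that $\lambda^{-4}\le\eps\le\lambda^{-3}$.

\subsection{Modulation and energy estimates}

Let
\[
\rho=|\phi|^2,\qquad J=2\Im(\bar\phi\,\partial_x\phi),\qquad p=\tfrac12\int J,\qquad\tilde J=J-2p\rho .
\]
With $E_1(u)=\int(|u'|^2-\frac2{q+1}|u|^{q+1})$ and $E_2(\phi)=\int(|\phi'|^2-2\lambda|\phi|^4)$, define
\[
A=E_1(u)-E_1(Q),\qquad B=E_2(\phi)-p^2-E_2(\Phi),\qquad\cK=A/\eps+B .
\]
Note that $B=E_2(e^{-ipx}\phi)-E_2(\Phi)$. The equation for $\phi$ gives
\begin{equation}\label{ident}
\partial_t\rho=-\partial_xJ,\qquad\dot p=\beta\int\rho\,\partial_x|u|^2,\qquad\dot B=\beta\int\tilde J\,\partial_x|u|^2 .
\end{equation}
Conservation of energy says that
\[
h=\cK+p^2-\beta\int|u|^2\rho
\]
is constant. By \eqref{standing}, $|y(0)+D|\le1$ and
\begin{equation}\label{init}
\cK(0)+|p(0)-v/2|+|h-v^2/4|\lesssim e^{-D/200},\qquad e^{-D/300}\le\eps^2v^2 .
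\end{equation}

\begin{lemma}[Modulation]\label{modul}
For all $t$ we have $A,B\ge0$ and $\cK+p^2\lesssim1$. We can write
\[
u=e^{i\theta}(Q+w)(x-x_1),\qquad\phi=e^{i\theta_2+ipx}(\Phi+r)(x-x_2),
\]
where $\theta,x_1,x_2$ are $C^1$, $\langle w,iQ\rangle=0$, and
\[
\|w\|_{H^1}^2\lesssim A,\qquad\|r'\|^2+\lambda^2\|r\|^2\lesssim B .
\]
In particular \eqref{shape} holds.
\end{lemma}

\begin{proof}
We use the following form of the stability of ground states \cite{CL,We86}. If $\|f\|=\|Q\|$, then $E_1(f)\ge E_1(Q)$. If the difference is small, it controls the square of the $H^1$ distance from $f$ to $\{e^{i\theta}Q(\cdot-a)\}$. After rescaling by $\lambda$, the cubic case of this statement applies to $e^{-ipx}\phi$, with energy difference $B/\lambda^2$.

The Gagliardo--Nirenberg inequality gives $\|u\|_\infty^2\lesssim1+A$. Since $h\le1$, we get $\cK+p^2\lesssim1$. Thus both decompositions hold with some centers $\bar x_1,\bar x_2$. Now
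\[
\Big|\int|u|^2\tanh(x-\bar x_1)\Big|\lesssim\sqrt A,\qquad\Big|\int\rho\tanh(x-\bar x_2)\Big|\lesssim\|x\Phi\|\|r\|+\|r\|^2\lesssim\lambda^{-2}\sqrt B .
\]
Hence $|x_1-\bar x_1|\lesssim\sqrt A$ and $|x_2-\bar x_2|\lesssim\lambda^{-2}\sqrt B$, and moving the centers to $x_1,x_2$ preserves the bounds. So does the choice $\theta=\arg\int uQ(\cdot-x_1)$. The $C^1$ regularity follows from the implicit function theorem.
\end{proof}

\subsection{Control of the modulation parameters}

In the rest of this section, functions of $x$ are written in the frame centered at $x_1$. Set
\[
\se=e^{-|y|},\qquad\rho_y=\Phi^2(\cdot-y),\qquad V=\beta Q^2,\qquad V_\lambda=V*\Phi^2,\qquad\mathsf m=|Q+w|^2-Q^2 .
\]
Uniformly for large $\lambda$, we have $V_\lambda(y)\simeq\se^2$ and $|V_\lambda'(y)|\lesssim\se^2$, and $V_\lambda'/V_\lambda\to\mp2$ as $y\to\pm\infty$. The energy lost by the particle is
\[
\cD=h-p^2+V_\lambda(y).
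\]
The equation for $w$ is
\begin{equation}\label{eqw}
\partial_tw=\cA w+i\eps\beta\rho(Q+w)+if(w)-i(\dot\theta-1)(Q+w)+\dot x_1(Q+w)',
\end{equation}
where the nonlinear remainder satisfies $\|f(w)\|_{H^1}\lesssim\|w\|_{H^1}^2$ because $q\ge3$.

\begin{lemma}\label{control}
For all $t$,
\begin{gather}
|\dot x_1|\lesssim\sqrt A,\qquad|\dot\theta-1|\lesssim\sqrt A+\eps,\qquad|\dot x_2-2p|\lesssim\lambda^{-2}\sqrt B+B/\lambda,\label{c1}\\
\Big|\int V(\rho-\rho_y)\Big|+\Big|\int V'(\rho-\rho_y)\Big|\lesssim\lambda^{-2}(\se^2\sqrt B+B),\label{c2}\\
|\dot p-V_\lambda'(y)|\lesssim\se\sqrt{\eps\lambda\cK}+\lambda^{-2}\cK,\label{c3}\\
|\cK-\cD|\lesssim\se\sqrt{\eps\cK}+\lambda^{-2}\cK .\label{c4}
\end{gather}
Consequently,
\begin{equation}\label{c5}
|\dot y-2p|\lesssim\sqrt{\eps\cK}+\cK/\lambda,\qquad\cK\le2\cD+C\eps\se^2,\qquad|\cD|\le2\cK+C\eps\se^2 .
\end{equation}
\end{lemma}

\begin{proof}
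Differentiating the definition of $x_2$ and using $\int\tilde J=0$, we get
\[
(\dot x_2-2p)\int\rho\sech^2(x-y)=-\int\tilde J\tanh^2(x-y).
\]
Up to a translation by $y$, we have $|\tilde J|\le2(\Phi|r'|+|\Phi'||r|+|r||r'|)$. Also $\|x^2\Phi\|\lesssim\lambda^{-2}$ and $\|x^2\Phi'\|\lesssim\lambda^{-1}$. This gives the bound on $\dot x_2$. The bound on $\dot x_1$ is obtained in the same way, since the current of $u$ is $O(\sqrt A)$ in $L^1$. Pairing \eqref{eqw} with $iQ$ gives the bound on $\dot\theta$.

For \eqref{c2}, let $W$ be $V$ or $V'$. Since $\int(\rho-\rho_y)=0$, we may replace $W$ by $W-W(y)$, which is $O(\min(1,\se^2|x-y|e^{2|x-y|}))$. The integral is then $O(\se^2\lambda^{-1}\|r\|+\|r\|^2)$.

By \eqref{ident} and the definitions of $h$ and $\cD$,
\[
\dot p-V_\lambda'(y)=\int V'(\rho-\rho_y)+\beta\int\mathsf m'\rho,\qquad\cK-\cD=\int V(\rho-\rho_y)+\beta\int\mathsf m\rho .
\]
We have $|\mathsf m'|\lesssim Q(|w|+|w'|)+|w||w'|$ and $\rho\le2\rho_y+2|r(\cdot-y)|^2$. Moreover $\|\rho_y\|\lesssim\sqrt\lambda$, $\|Q\rho_y\|\lesssim\sqrt\lambda\,\se$ and $\|r\|_{L^4}^2\lesssim\lambda^{-3/2}B$. Hence
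\[
\int|\mathsf m'|\rho\lesssim\sqrt\lambda(\se\sqrt A+A)+\lambda^{-3/2}\sqrt A\,B,\qquad\int|\mathsf m|\rho\lesssim\se\sqrt A+A+\lambda^{-2}B .
\]
Since $A\le\eps\cK\lesssim\eps$, this proves \eqref{c3} and \eqref{c4}. The bounds \eqref{c5} follow from \eqref{c1} and \eqref{c4}.
\end{proof}

\subsection{The approach}

\begin{lemma}\label{approach}
The first zero $t_1$ of $y$ exists. On $[0,t_1]$ we have $\dot y\simeq v+\se$ and $\cK\lesssim\eps^2+\eps\lambda^2\se^2$.
\end{lemma}

\begin{proof}
We have $\dot\cD=-2p(\dot p-V_\lambda')+V_\lambda'(\dot y-2p)$. By \eqref{c3} and \eqref{c5},
\[
|\dot\cD|\lesssim(|p|+\se)\big(\eps\lambda^2\se^2+|\cD|/\lambda\big).
\]
Consider the maximal interval starting at $0$ on which $y\le0$ and $|\cD|\le\lambda^{-1/2}(v^2+\se^2)$. There $p^2=h-\cD+V_\lambda\simeq v^2+\se^2$, so $p$ stays positive, and $\dot y\simeq p$ by \eqref{c5}. We use $y$ as the variable and apply Gronwall's lemma. With \eqref{init}, this gives
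\[
|\cD|\le e^{C(D+1)/\lambda}|\cD(0)|+C\eps\lambda^2\se^2\lesssim\eps^2v^2+\eps\lambda^2\se^2 .
\]
This improves the assumed bound, so the interval extends until $y=0$. The bound on $\cK$ follows from \eqref{c5}.
\end{proof}

Let $t_0<t_1$ be the time at which $\se=\sqrt\eps$. Then
\begin{equation}\label{t0}
\cK(t_0)\lesssim\eps^2\lambda^2=o(\eps),\qquad t_1-t_0\lesssim\frac{\log\lambda}{v+\sqrt\eps}.
\end{equation}

\subsection{The bootstrap argument}

A time is \emph{near} if $\se\ge\sqrt\eps\log\lambda$, and \emph{far} otherwise. A \emph{passage} is a maximal interval of near times. Let $T=(\log\lambda)^3/(v+\sqrt\eps)$. We write $f\lessapprox g$ when $f\le C_N(\log\lambda)^Cg$.

\begin{lemma}[Bootstrap]\label{boot}
Let $I=[t_0,t']$ have length at most $T$ and meet at most $N+1$ passages. If $\cK\le\eps\log\lambda$ on $I$, then $\cK\le C_N\eps$ on $I$. Moreover, at the far times of $I$ between the $n$-th passage and the next one,
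\begin{equation}\label{far}
B=o(\eps),\qquad\|\Pi w-\eps U(t-t_n)\Sigma_n\|_X=o(\eps),\qquad p^2=V_\lambda(y)-\eps(a_n+o(1)).
\end{equation}
\end{lemma}

By \eqref{t0} and continuity, the hypothesis on $\cK$ can then be dropped.

\begin{proof}
\emph{Step 1: the trajectory.} On $I$ we have $A\lessapprox\eps^2$ and $B\lessapprox\eps$. Lemma \ref{control} gives
\begin{equation}\label{traj}
p^2=\tfrac{v^2}4+V_\lambda(y)+O(\eps\log\lambda),\qquad|\dot y-2p|\lessapprox\eps,\qquad|\dot p-V_\lambda'(y)|\lessapprox\eps\sqrt\lambda\,\se+\eps\lambda^{-2}.
\end{equation}
At near times it follows that $|\dot y|\simeq|p|\simeq v+\se$ and $|\dot p|\lesssim\se^2$. So $y$ is monotone on each passage, and the $m$-th passage contains exactly one zero $t_m$, which is simple. Uniformly for bounded $s$,
\begin{equation}\label{parab}
(y,\dot y,2p,2\dot p)(t_m+s)=(-1)^{m-1}(y_0,\dot y_0,\dot y_0,\ddot y_0)(s)+o(1).
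\end{equation}
At far times, $\se+|p|+|\dot y|\lesssim v+\sqrt\eps\log\lambda$. Altogether,
\begin{equation}\label{int}
\int_I(\se+|p|+|\dot y|)\,dt\lessapprox1,\qquad|I|\lessapprox\eps^{-1/2}.
\end{equation}

\emph{Step 2: the light wave is not excited.} Let $\tilde B=B-\int V(\rho-\rho_y)$. By \eqref{ident},
\[
\frac{d\tilde B}{dt}=\beta\int\mathsf m'\tilde J-(2p-\dot x_1)\int V'(\rho-\rho_y)+(\dot x_2-2p)V_\lambda'(y).
\]
We have $\|\tilde J\|\lesssim\sqrt{\lambda B}$ and $\|Q\tilde J\|\lesssim\se\sqrt{\lambda B}+B$. With \eqref{c1} and \eqref{c2}, this yields
\[
\Big|\frac{d\tilde B}{dt}\Big|\lessapprox\eps\sqrt{\eps\lambda}\,\se+\eps^2+(|p|+\eps)\lambda^{-2}\sqrt\eps+\se^2\big(\lambda^{-2}\sqrt\eps+\eps/\lambda\big).
\]
By \eqref{int}, the integral over $I$ is $\lessapprox\eps/\lambda+\lambda^{-2}\sqrt\eps$. This is $o(\eps)$ by the lower bound in \eqref{regime}. Using \eqref{t0} and \eqref{c2}, we conclude that $B=o(\eps)$ on $I$.

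\emph{Step 3: the linear response.} Let $F(y)=\Pi(i\beta Q\rho_y)$, and let $z$ solve
\[
\partial_tz=\cA z+F(y(t)),\qquad z(t_0)=0 .
\]
Primes on $F$ denote derivatives in $y$. For $l=0,1,2$,
\[
\|F^{(l)}\|_{H^{-1-l}}\lesssim\se,\qquad\|F'\|_{H^{-1}}\lesssim\sqrt\lambda\,\se,\qquad\|F\|_{H^1}+\|F'\|_{H^1}\lesssim\lambda^{5/2}\se .
\]
Set $\tilde z=z+\cA^{-1}F+2p\cA^{-2}F'$. Then $\|\tilde z-z\|_X\lesssim\se$, and
\[
\partial_t\tilde z=\cA\tilde z+(\dot y-2p)\cA^{-1}F'+G,\qquad G=2\cA^{-2}(\dot pF'+p\dot yF'').
\]
By \eqref{traj} and \eqref{int}, the middle term has $L^1(I;X)$ norm $\lessapprox\eps\sqrt\lambda$. The integral of $\|G\|_X$ over the far times is $\lessapprox\sqrt\eps$. At near times $\|G\|_X\lesssim\se|\dot y|$, so the part of a passage where $|y|\ge R$ contributes $O(e^{-R})$. On the rest of the passage we use \eqref{parab}, together with $F^{(l)}\to F_0^{(l)}$ in $H^{-3}$, locally uniformly in $y$. Letting $R\to\infty$, we find that the $m$-th passage contributes $U(t-t_m)Z_m+o(1)$ to Duhamel's formula. Therefore $\|z\|_X\le C_N$ on $I$, and at the far times following the $n$-th passage,
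\begin{equation}\label{zlin}
z(t)=U(t-t_n)\Sigma_n+o(1)\quad\text{in }X .
\end{equation}
We also need a rough bound in $H^2$. The function $\partial_tz$ solves the linear equation with source $\dot yF'$, so $\|\partial_tz\|_X\lessapprox\lambda^{5/2}$. Hence $\|z\|_{H^3}\lessapprox\lambda^{5/2}$, and $\|z\|_{H^2}\lessapprox\lambda^{5/4}$ by interpolation.

\emph{Step 4: comparison with $w$.} Write $w=\eps z+g+\kappa$ with $g\in X$ and $\kappa\in\cN$. Then $\|\kappa\|_{H^2}\lesssim\sqrt A$. Since $\Pi$ annihilates $iQ$ and $Q'$, equation \eqref{eqw} gives $\partial_tg=\cA g+\dot x_1\Pi g'+\Pi\mathcal R$, where
\[
\mathcal R=i\eps\beta\big(Q(\rho-\rho_y)+\rho w\big)+if(w)-i(\dot\theta-1)w+\dot x_1(\eps z'+\kappa').
\]
We have $\|Q(\rho-\rho_y)\|_{H^1}\lesssim\se\sqrt{\lambda B}+B$ and $\|\rho\|_{H^1}\lesssim\lambda^{3/2}$. Thus
\[
\|\mathcal R\|_{H^1}\lessapprox\eps\sqrt{\eps\lambda}\,\se+\eps^2\lambda^{3/2},\qquad\int_I\|\mathcal R\|_{H^1}\,dt\lessapprox\eps\sqrt{\eps\lambda^3}.
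\]
The last quantity is $o(\eps)$ by the upper bound in \eqref{regime}. Since $\cL g\perp\cN$, an integration by parts gives $\langle\cL g,\Pi g'\rangle=\langle\cL g,g'\rangle=O(\|g\|^2)$. Hence
\[
\frac d{dt}\|g\|_X^2\lesssim|\dot x_1|\,\|g\|_X^2+\|\mathcal R\|_{H^1}\|g\|_X .
\]
For $H^1$ solutions this inequality is justified by mollifying the equation for $g$. We have $\int_I|\dot x_1|=o(1)$, and $\|g(t_0)\|_X=o(\eps)$ by \eqref{t0}. Therefore $\|g\|_X=o(\eps)$ on $I$.

\emph{Step 5: the energy.} Let $P=\Im\int\bar u\,\partial_xu$. The mass constraint gives $\langle w,Q\rangle=O(A)$, and $2\langle w,iQ'\rangle=-P+O(A)$. These two pairings determine $\cL\kappa$, and $\langle\cL\kappa,\kappa\rangle=O(P^2+A^2)$. Expanding $E_1$, we get
\[
A=\langle\cL w,w\rangle+O(A^{3/2})=\|\Pi w\|_X^2+O(P^2+A^{3/2}).
\]
The total momentum $P+\eps p$ is conserved, so $|P|\lesssim\eps(|p|+v)$. Thus $A\le C_N\eps^2$ on $I$, and with Step 2, $\cK\le C_N\eps$. At far times $P=o(\eps)$. There \eqref{zlin} and \eqref{c4} give $\cD=\cK+o(\eps)=\eps(\|\Sigma_n\|_X^2+o(1))$. Since $h=v^2/4+o(\eps)$, this proves \eqref{far}.
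\end{proof}

\subsection{Conclusion}\label{concl}

We prove Proposition \ref{law} by induction on $n$, together with the bound $t_n-t_0\le C_N\log\lambda/(v+\sqrt\eps)$. For $n=1$ this bound is \eqref{t0}. All the times considered below stay in $[t_0,t_0+T]$, so Lemma \ref{boot} applies. By symmetry we may assume that $y>0$ after the $n$-th passage. That passage ends with $p>0$.

\emph{Case $a_n\ge\delta$.} Here $a_n\le C_N$ and $v^2\le C_N\eps$. A passage lasts $O(\int e^{|y|}dy)=o(\eps^{-1/2})$, and $|p|\simeq\sqrt\eps\log\lambda$ at its endpoints. During the far times that follow, \eqref{traj} and \eqref{far} give
\[
\dot p=-(2+o(1))(p^2+\eps a_n).
\]
Since $|p|\le C_N\sqrt\eps\log\lambda$ at far times, these times come to an end. The next passage starts with $p<0$, after a time
\[
(1+o(1))\int_\R\frac{dp}{2(p^2+\eps a_n)}=\frac{\pi+o(1)}{2\sqrt{\eps a_n}} .
\]
This gives the formula for $t_{n+1}-t_n$, and shows that $t^*$ is far. The bound on $y(t^*)$ follows from $V_\lambda(y)\ge\eps(a_n-o(1))$. Finally \eqref{farfield} follows from \eqref{far}, because $Q$, $\kappa$ and $\Phi(\cdot-y)$ are exponentially small on $|x|>\eps^{-1/2}$. This proves (i).

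\emph{Case $a_n\le-\delta$.} Here $\eps|a_n|\simeq v^2\gtrsim\eps$, with constants depending on $N$ and $\delta$. By \eqref{far}, $p$ stays positive and $\dot y\gtrsim v$ at far times. So, within a time $o(T)$ and without a new zero, we reach a time $t^*$ at which
\begin{equation}\label{exit}
y(t^*)=(\log\lambda)^2,\qquad p(t^*)=p_*=(1+o(1))\sqrt{\eps|a_n|}\simeq v .
\end{equation}
We finish the proof of (ii) in Section \ref{escape}.

\section{Almost monotonicity of the localized momentum}\label{sec4}

\subsection{An estimate valid for all time}

\begin{lemma}\label{mono}
Assume \eqref{standing} and $\lambda^{-2}\le\ell\le1$. Suppose that on $[t^*,t']$,
\[
\int_{\ell\le\xi\le2\ell}\big(|u_1|^2+\lambda^2|u_2|^2\big)dx\le\eps K .
\]
Then, however large $t'$ is,
\[
\Ploc(t')\ge\Ploc(t^*)-C\eps\Big(\frac K{\ell^3s_0^2}+\frac{K^3\log\lambda}{\ell\lambda^4}\Big)-\eps^3 .
\]
\end{lemma}

\begin{proof}
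We use $s$ as the time variable and take $x_1(t^*)=0$. By Lemma \ref{modul}, both components are bounded in $H^1$, uniformly in $\lambda$. The local conservation laws are $\partial_s\varrho+\partial_x\jmath=0$ and $\partial_s\jmath+\partial_x\mathsf T=0$, where
\[
\mathsf T=4\sum_j|\partial_xu_j|^2-\partial_{xx}\varrho-\varpi,\qquad\varpi=\tfrac{2(q-1)}{q+1}|u_1|^{q+1}+\mu|u_2|^4+2\beta|u_1u_2|^2 .
\]
Note that $\varpi\lesssim|u_1|^4+\mu|u_2|^4$. For every $\sigma\in\R$,
\begin{equation}\label{square}
\mathsf T-2\sigma\jmath+\sigma^2\varrho=\sum_j|2\partial_xu_j-i\sigma u_j|^2-\partial_{xx}\varrho-\varpi .
\end{equation}

\emph{Step 1: polynomial times.} By the conservation laws and \eqref{square},
\begin{equation}\label{dP}
\frac{d\Ploc}{ds}=\frac1s\int\Psi''(\xi)\Big(\sum_j|2\partial_xu_j-i\xi u_j|^2-\varpi\Big)-\frac1{s^3}\int\Psi''''(\xi)\varrho .
\end{equation}
Write $\Psi''(\xi)=\ell^{-1}\chi_s^2$ with $\chi_s=\chi(\xi/\ell)$. Let $m_j$ be the mass of $u_j$ in $\{\ell\le\xi\le2\ell\}$, and put $(\mu_1,\mu_2)=(1,\mu)$. For any $c>0$,
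\[
\mu_j\int\chi_s^2|u_j|^4\le\mu_jm_j\|\chi_su_j\|_\infty^2\le c\big\|\partial_x(\chi_s|u_j|)\big\|^2+C_c\,\mu_j^2m_j^3 .
\]
Moreover $\|\partial_x(\chi_s|u_j|)\|^2\lesssim\int\chi_s^2|2\partial_xu_j-i\xi u_j|^2+m_j/(\ell s)^2$. Since $\mu=4\lambda/\eps$, we have $m_1^3+\mu^2m_2^3\lesssim\eps K^3\lambda^{-4}$. Taking $c$ small, we obtain
\[
\frac{d\Ploc}{ds}\ge-\frac{C\eps}{\ell s}\Big(\frac K{\ell^2s^2}+\frac{K^3}{\lambda^4}\Big).
\]
This proves the lemma as long as $s$ is bounded by a fixed power of $\lambda$.

\emph{Step 2: later times.} Let $C_*$ denote quantities bounded by a fixed power of $\lambda$. It remains to show that
\begin{equation}\label{late}
\Ploc(s_2)\ge\Ploc(s_1)-C_*s_1^{-1/20}\qquad\text{for }s_2\ge s_1\ge1,
\end{equation}
because the loss is at most $\eps^3$ once $s_1$ is a large enough power of $\lambda$. By dyadic summation, we may assume that $s_1,s_2\in[R,2R]$.

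By conservation of mass, there is a $C^1$ function $G(s,x)$ with $\partial_xG=-\int_x^\infty\varrho$ and $\partial_sG=\int_x^\infty\jmath$. It satisfies
\[
\partial_{xx}G=\varrho,\qquad\partial_{sx}G=-\jmath,\qquad\partial_{ss}G=\mathsf T,\qquad|\partial_xG|\lesssim1 .
\]
The function $g(s)=\int\Psi''(\sigma)G(s,\sigma s)\,d\sigma$ has derivative $\Ploc$. We claim that on $[R,2R]$ it is within $C_*R^{9/10}$ of a convex function.

Let $L=\sqrt R$. Let $G_L$ be the convolution of $G$ in $x$ with a smooth probability density of scale $L$, supported in $[-L,L]$. Then $G_L$ is $C^2$. For fixed $\sigma$, define
\[
G^*(s)=\max_{x\in\R}\big(G_L(s,\sigma s+x)-R^{-9/10}x^2\big).
\]
Since $G$ is Lipschitz in $x$, we have $|G^*(s)-G(s,\sigma s)|\lesssim R^{9/10}$.

Fix $s$, let $x_*$ be a maximizer, and put $\bar x=\sigma s+x_*$. The point is that there is little mass near $\bar x$. Indeed, let $m$ be the mass of $\varrho(s)$ in $[\bar x-2L,\bar x+2L]$. Comparing $x_*$ with $x_*\pm4L$, we get
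\[
Lm\le G_L(s,\bar x+4L)+G_L(s,\bar x-4L)-2G_L(s,\bar x)\le32L^2R^{-9/10}.
\]
So $m\le32R^{-2/5}$. The $H^1$ bound then gives $\varrho\lesssim m^{1/2}$ on $[\bar x-L,\bar x+L]$. By \eqref{square},
\[
(\partial_s+\sigma\partial_x)^2G_L(s,\bar x)\ge-C\big(mL^{-3}+\mu m^{3/2}L^{-1}\big)\ge-C_*R^{-11/10}.
\]
Thus, at every $s$, the continuous function $G^*$ is touched from below by a $C^2$ function whose second derivative at $s$ is at least $-C_*R^{-11/10}$. It follows that $G^*(s)+C_*R^{-11/10}(s-R)^2$ is convex. Integrating against $\Psi''(\sigma)\,d\sigma$ proves the claim.

By \eqref{dP} we also have $g''\ge-C_*/R$ on $[R,2R]$. Let $\tau=R^{19/20}$. If $s_2-s_1\le\tau$, this gives \eqref{late} directly. Otherwise, the bound on $g''$ and the claim give
\begin{align*}
g'(s_1)&\le\frac{g(s_1+\tau)-g(s_1)}\tau+\frac{C_*\tau}R\\
&\le\frac{g(s_2)-g(s_2-\tau)}\tau+\frac{C_*\tau}R+\frac{C_*R^{9/10}}\tau\le g'(s_2)+C_*R^{-1/20}.\qedhere
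\end{align*}
\end{proof}

\subsection{End of the proof of Proposition \ref{law}}\label{escape}

We start from \eqref{exit}. Constants here may depend on $N$ and $\delta$. Take $\ell=p_*/2$ and $s_0=(\log\lambda)^2/(2p_*)$. Consider the maximal interval starting at $t^*$ on which $p\ge\frac34p_*$ and $y\ge\frac12(\log\lambda)^2$.

On this interval, \eqref{c5} gives $\cK\le2h+C\se^2\lesssim v^2$. Hence $|\dot x_1|+|\dot x_2-2p|=o(v)$ by \eqref{c1}. Therefore $y$ is increasing, and
\[
|x_1-x_1(t^*)|\le\tfrac1{10}p_*s,\qquad x_2-x_1(t^*)\ge\tfrac75p_*s .
\]
The region $\{\ell\le\xi\le2\ell\}$ thus lies between the two waves, at distance at least $\frac15(\log\lambda)^2$ from both. Their tails there are smaller than any power of $\eps$. By Lemma \ref{modul}, the hypothesis of Lemma \ref{mono} holds with $K=Cv^2$, and
\[
\Ploc=\eps(2p-\bar\sigma)+O(\eps v^2),\qquad\bar\sigma=\int\sigma\Psi''(\sigma)\,d\sigma .
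\]
Lemma \ref{mono} now gives
\[
p\ge p_*-C\big(v^2+v(\log\lambda)^{-4}+v^5\lambda^{-4}\log\lambda+\eps^2\big)=(1-o(1))p_* .
\]
So the interval is $[t^*,\infty)$. On the other hand $\cD\ge-C\eps\se^2$ by \eqref{c5}, so $p^2=h-\cD+V_\lambda\le(1+o(1))v^2/4$. Since $\dot y=2p+o(v)$, this proves (ii). \qed

\subsection{Proof of Proposition \ref{trap}}

Consider the maximal interval starting at $t^*$ on which $|y|\le\log(1/\eps)$. We have $|\dot x_1|\lesssim\sqrt\eps$ and $s\ge\eps^{-1/2}$. So both centers stay within $s/2$ of $x_1(t^*)$, and the tails of the two waves are negligible in $\{\xi\ge1\}$. By Lemma \ref{modul}, Lemma \ref{mono} applies with $K=C$. Using \eqref{regime}, we get
\[
\Ploc(t)\ge C_0\eps^2-C\eps\big(s_0^{-2}+\lambda^{-4}\log\lambda\big)-\eps^3\ge(C_0-C)\eps^2 .
\]
On the other hand, Lemma \ref{modul} gives $\Ploc\lesssim\eps\cK+\eps^2$. By \eqref{c5} and $v\le v_c$, we have $\cK\le2h+C\se^2\lesssim\eps+\se^2$. Hence
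\[
(C_0-C)\eps\le C\se^2 ,
\]
with constants that depend only on $q$ and $\beta$. For $C_0$ large this gives $|y|\le\frac12\log(1/\eps)-1$. The interval is therefore $[t^*,\infty)$. \qed

\appendix

\section{Proof of the lemmas on the linearized flow}\label{app}

We use the fourth order formulation of Chang, Gustafson, Nakanishi and Tsai \cite[Section 3]{CGNT}. Let $S=\partial_x-Q'/Q$. Then $L_-=S^*S$, the operator $S$ is onto with kernel spanned by $Q$, and $S^*:H^{s+1}\to H^s\cap Q^\perp$ is an isomorphism. Also $S(xQ)=Q$ and $S^*Q=-2Q'$.

For $3\le q\le5$, the operator $\cH=SL_+S^*$ is self-adjoint with domain $H^4$, and its essential spectrum is $[1,\infty)$. It is nonnegative because $L_+\ge0$ on $Q^\perp$ \cite{We85}. A function $g$ lies in its kernel if and only if $S^*g\in\operatorname{span}\{Q',\Lambda Q\}\cap Q^\perp$. Hence the kernel is spanned by $Q$ if $q<5$, and by $Q$ and $xQ$ if $q=5$.

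Let $q<5$ and $\Omega=\cH^{1/2}$. In what follows $Q^\perp$ is taken in complex $L^2$, and $\pi$ is the orthogonal projection onto it. The map
\[
\cU z=\Omega(S^*)^{-1}\Re z+iS\Im z
\]
is an isometry from $X$ onto $Q^\perp$. It satisfies $\cU\cA=-i\Omega\,\cU$, and $\cU\Pi(if)=i\pi Sf$ for real $f$. Therefore
\begin{equation}\label{UZ}
\cU Z=-i\beta\int_\R e^{is\Omega}\Omega^{-2}\pi S\,\partial_s^2\big[Q\delta_{y_0(s)}\big]ds .
\end{equation}

\begin{proof}[Proof of Lemma \ref{cubic}]
Here $Q=\sqrt2\sech x$, $S=\partial_x+\tanh x$ and $SS^*=M$. Let $W=\sech^2x$. Expanding, and using $W'=-2W\tanh x$, we find
\[
SL_+S^*=M^2+4\partial_xW\partial_x+2W''-4W+4W^2=L_-^2 .
\]
This is the mirror identity of \cite{CGNT}. Thus $\Omega=L_-$. Now $SL_-=MS$, and $M^{-1}S$ is an isometry from $Q^\perp$ to $H^1$. So
\[
\cT z=M^{-1}S\,\cU z=SM^{-1}S\Re z+iM^{-1}S^2\Im z
\]
is an isometry which intertwines $U(t)$ and $e^{-itM}$. It commutes with $x\mapsto-x$. Replacing $S$ by $\partial_x+1$ gives the multiplier $\cT_+$ with symbol $(1+ik)/(1-ik)$. The estimate on $x>R$ follows, because $1-\tanh x=O(e^{-2x})$ and the kernels of $M^{-1}$ and $\cT_+^{-1}$ decay exponentially.

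Since $S^2(Qf)=Qf''$, formula \eqref{UZ} gives
\[
\widehat{\cT Z}(k)=\frac{-i\beta}{(1+k^2)^3}\int e^{i(1+k^2)s}\partial_s^2\big[f_k(y_0(s))\big]ds,\qquad f_k(y)=\partial_y^2\big(Q(y)e^{-iky}\big).
\]
We have $\sinh y_0(s)=cs$ with $c=\sqrt{8\beta}$, and $a=(1+k^2)/c$. Take $y=y_0(s)$ as the variable and move the contour to $\Im y=\pi/4$, where $e^{ia\sinh y}$ decays faster than any exponential. Integrate by parts twice in $s$. Since
\[
f_k(y)\cosh y=\sqrt2\big((1-k^2)e^{-iky}-2\partial_y(e^{-iky}\tanh y)\big),
\]
one more integration by parts gives
\[
\widehat{\cT Z}(k)=\frac{i\sqrt2\,\beta}{c(1+k^2)}\int_{\Im y=\pi/4}e^{ia\sinh y-iky}\big(1-k^2+2ia\sinh y\big)dy .
\]
The integrand is now entire. Moving the contour to $\Im y=\pi/2$ yields the stated formula, and \eqref{Gamma} follows from Plancherel's theorem.

The function $b$ is real analytic. Substituting $s=\sigma/k$ in its definition, we obtain as $k\to\infty$
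\[
k^{-1}e^{a}b(k)\to-\Big(1+\frac2c\Big)\int_0^\infty e^{-\sigma^2/(2c)}\cos\sigma\,d\sigma\ne0 .
\]
So the zeros of $b$ are isolated.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mode}]
That an internal mode appears near $q=5$ is known \cite{CP,CGNT}; we need its coupling to the orbit. The operator $\cH:H^4\to L^2$ depends continuously on $q$ and preserves parity. At $q=5$, zero is a simple isolated eigenvalue on odd functions, and also on even functions. So for $q<5$ close to $5$, $\cH$ has a real, odd, normalized eigenfunction $g_q$ with eigenvalue $\nu^2>0$. As $q\to5$, we have $\nu\to0$, and $g_q$ converges in $H^4$ to $xQ/\|xQ\|$. On $\{Q,g_q\}^\perp$ we have $\cH\ge c>0$ uniformly in $q$. Thus the composition of $\cH^{-1}$ with the projection onto this space is bounded from $H^{-4}$ to $L^2$, uniformly in $q$.

Let $X'=\cU^{-1}(\mathbb Cg_q)$, and let $X''$ be its orthogonal complement. Since $\cU$ reverses parity, $X'$ consists of even functions. Write $y_0(s)=Y(\sqrt\beta s)$, where $\dot Y=2Q(Y)$. Uniformly in $q$, we have $Q(Y(\tau))\simeq(1+|\tau|)^{-1}$. From \eqref{UZ},
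\[
\|Z''\|_X\lesssim\beta^{3/2}\int\big\|\partial_\tau^2[Q\delta_{Y(\tau)}]\big\|_{H^{-3}}d\tau\lesssim\beta^{3/2},
\]
with a constant independent of $q$ and $\beta$. Since $QS^*g_q=-(Qg_q)'$, the same formula gives, with $\omega=\nu/\sqrt\beta$,
\[
\|Z'\|_X=\frac{\sqrt\beta}{\omega^2}\Big|\int e^{i\omega\tau}\psi_q(\tau)\,d\tau\Big|,\qquad\psi_q=\partial_\tau^2\big[(Qg_q)'(Y(\tau))\big].
\]
By dominated convergence, $\psi_q\to\psi_5$ in $L^1$. The function $\psi_5$ is real and not identically zero. So we can fix $\omega>0$ at which its Fourier transform does not vanish. Choose $\beta=\nu^2/\omega^2$. Then $\|Z'\|_X\gtrsim\sqrt\beta$, and $\|Z''\|_X/\|Z'\|_X\lesssim\beta\to0$ as $q\to5$.
\end{proof}

\end{document}
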